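\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:reductive}}
\newtheorem*{introB}{Theorem \ref{thm:general}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\renewcommand{\AA}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
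\newcommand{\cU}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\renewcommand{\O}{\mathcal O}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Destackification of Artin Stacks Without Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Destackification turns an orbifold into a root stack over a smooth space. Its known extension to Artin stacks requires a good moduli space, and deletes unstable points along the way.

We determine which Artin stacks in characteristic zero can be destackified by a proper modification, with no moduli space assumed. An integral stack with affine diagonal has a modification which is a reductive gerbe over a stack \'etale over a generalized root stack of a smooth projective variety if and only if all of its stabilizers are reductive. For arbitrary stabilizers which are generically trivial, we obtain a smooth morphism to a generalized root stack, and show that the whole obstruction is an effective divisor.
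\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is how simple an Artin stack can be made by a proper birational modification. For finite stabilizers the answer is the destackification theorem of Bergh \cite{Bergh} and Bergh--Rydh \cite{BR}: a smooth tame stack can be modified into a gerbe over a root stack of a smooth algebraic space. For infinite stabilizers there is Kirwan's partial desingularization \cite{Kirwan}, which Edidin and Rydh \cite{ER} extended to stacks with a stable good moduli space. That procedure uses the moduli space at every step, and it is not proper, since each blowup is followed by the removal of an unstable locus. Many stacks have no good moduli space, the simplest being $[\PP^1/\GG_m]$. We treat the problem for such stacks, and we remove no points.

Root stacks have finite stabilizers, so they must first be generalized. Let $\A=[\AA^1/\GG_m]$. A smooth variety $B$ with a simple normal crossing divisor $D_1+\dots+D_m$ maps to $\A^m$, and an $m\times n$ matrix $M$ of non-negative integers defines a monomial map $\A^n\to\A^m$. We call $B_M=B\times_{\A^m}\A^n$ a \emph{monomial stack} over $B$. Root stacks correspond to invertible diagonal matrices. We work over an algebraically closed field $k$ of characteristic $0$, and reductive groups need not be connected.

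\begin{introA}
Let $\X$ be an integral algebraic stack of finite type over $k$ with affine diagonal. The following are equivalent:
\begin{enumerate}
\item every stabilizer of $\X$ is reductive;
\item there is a diagram
\[
\X\xleftarrow{\ \pi\ }\X'\xrightarrow{\ g\ }\Y\xrightarrow{\ q\ }B_M
\]
in which $\pi$ is a projective modification, $g$ is a gerbe with reductive stabilizers, $q$ is representable, \'etale and birational, and $B_M$ is a monomial stack over a smooth projective variety.
\end{enumerate}
\end{introA}

A non-reductive stabilizer cannot be removed by any modification. Our second theorem describes what can be achieved in that case.

\begin{introB}
Let $\X$ be an integral algebraic stack of finite type over $k$ with affine diagonal and generically trivial stabilizer. Then there are a modification $\X'\to\X$, a monomial stack $B_M$ over a smooth projective pair $(B,D)$, and a smooth birational morphism $q\colon\X'\to B_M$ such that:
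\begin{enumerate}
\item the kernels of $q$ on stabilizers are unipotent;
\item the points of $\X'$ with non-reductive stabilizer form the support of an effective Cartier divisor $R$, away from which $q$ is representable and \'etale;
\item $K_{\X'}+E+R\sim f^*(K_B+D)$, where $f\colon\X'\to B$ is the induced map and $E$ is the pullback of the boundary of $B_M$; and
\item $R=0$ if and only if every stabilizer of $\X$ is reductive.
\end{enumerate}
\end{introB}

Along the way we prove a Chow lemma for stacks with affine diagonal (Proposition \ref{prop:chow}).

Several special cases and ingredients are known. When $\X$ has a dense open point, $B$ is a point; Geraschenko and Satriano \cite{GS} study such stacks, with reductive stabilizers, through their map to $\A^n$. Proposition \ref{prop:semisimple} is a variant of a result of Serganova in that paper. For the quotient of an affine variety by a torus, Theorem \ref{thm:reductive} can be read off from the work of Altmann and Hausen \cite{AH}, and Abramovich and Temkin \cite{AT} torify diagonalizable actions which have good quotients. Reichstein and Youssin \cite{RY} show that blowups make the stabilizers of a generically free action solvable. The log smooth map in Theorem \ref{thm:general} is an equivariant form of the weak toroidalization of Abramovich and Karu \cite{AK}. One could also approach that step through the relative desingularization of \cite{ATW}; we give a direct construction.

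\begin{remark}
In two respects our results are weaker than those of \cite{Bergh,BR}. We use resolution of singularities, and so say nothing in positive characteristic. Also, for smooth $\X$, only the first half of our construction (Section \ref{sec:local}) is a canonical sequence of blowups with smooth centers. The second half depends on the choice of $B$, and we do not know whether it can be carried out with smooth centers.
\end{remark}

\subsection*{Logical Dependence of Sections}
Section \ref{sec:reductive} uses Sections \ref{sec:monomial}, \ref{ssec:stabilizers} and \ref{sec:local}. Section \ref{sec:general} uses Sections \ref{sec:monomial}--\ref{sec:local}, and is independent of Section \ref{sec:reductive}.

\subsection*{Conventions}
Stacks are algebraic and of finite type over $k$, with quasi-compact separated diagonal. Points are $k$-points, and $G_x$ is the stabilizer of $x$. A \emph{modification} is a proper morphism of integral stacks which has finite diagonal and is an isomorphism over a dense open substack. It is \emph{projective} if it is representable and carries a relatively ample line bundle.

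\section{Monomial Stacks}\label{sec:monomial}

This section gives a criterion for a morphism to a monomial stack to be smooth, and a way to check it after resolving singularities.

\subsection{Log Smooth Morphisms}

\begin{definition}
A \emph{smooth pair} $(\Y,E)$ is a smooth stack with a simple normal crossing divisor $E=E_1+\dots+E_n$, whose irreducible components $E_i$ are smooth.
\end{definition}

The line bundles $\O(E_i)$ and their canonical sections define a smooth morphism $\Y\to\A^n$. If $\Y=Y$ is a scheme, this morphism is representable and $\Omega_{Y/\A^n}=\Omega_Y(\log E)$.

\begin{definition}
Let $(B,D_1+\dots+D_m)$ be a smooth pair with $B$ a variety, and let $M=(M_{ji})$ be an $m\times n$ matrix over $\NN$. The \emph{monomial stack} $B_M$ is $B\times_{\A^m}\A^n$, where $\A^n\to\A^m$ is given by $t_j=\prod_i x_i^{M_{ji}}$. Its \emph{boundary} is the divisor $x_1\cdots x_n=0$.
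\end{definition}

\begin{remark}\label{rmk:monomial}
The projection $B_M\to\A^n$ is smooth and representable. Hence $B_M$ is smooth, its stabilizers are diagonalizable, and it contains $B\setminus D$ as a dense open substack. These stacks are among the standard charts of Olsson's stack of log structures \cite{Olsson}.
\end{remark}

\begin{definition}
Let $(\Y,E)$ and $(B,D)$ be smooth pairs with $B$ a scheme. A morphism $f\colon\Y\to B$ is \emph{log smooth} if $f^{-1}(D)\subseteq E$ as sets and, on a smooth cover $Y\to\Y$ by a scheme, the pullback of $\Omega_B(\log D)$ is a subbundle of $\Omega_Y(\log E)$.
\end{definition}

The condition does not depend on the cover, and it is stable under composition.

\begin{lemma}\label{lem:smooth}
Let $f\colon(\Y,E)\to(B,D)$ be log smooth, and write $f^*D_j=\sum_iM_{ji}E_i$. Then the induced morphism $q\colon\Y\to B_M$ is smooth.
\end{lemma}
\begin{proof}
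Let $Y\to\Y$ be a smooth cover. Both $Y$ and $B_M$ are smooth and representable over $\A^n$. The map of relative cotangent bundles induced by $Y\to B_M$ is the subbundle inclusion in the definition. The Jacobian criterion, applied after base change along $\AA^n\to\A^n$, shows that $Y\to B_M$ is smooth.
\end{proof}

\subsection{Resolutions}

We use functorial resolution and principalization \cite[Theorems 3.35 and 3.36]{Kollar} in the following form. Given a reduced scheme $X$ and a smooth dense open $U\subseteq X$, there is a projective morphism $\Res(X,U)\to X$ which is an isomorphism over $U$, such that $\Res(X,U)$ and the complement of $U$ form a smooth pair. If $X$ is smooth, it is a sequence of blowups with smooth centers. The construction commutes with smooth base change. It therefore applies to stacks, and it is equivariant for algebraic group actions preserving $U$.

\begin{lemma}\label{lem:toric}
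Let $(S,F)$ be a smooth pair with $S$ a scheme, let $W\to S$ be a morphism of schemes, and let $W^\circ\subseteq W$ be open. Suppose that \'etale locally on $W$ and $S$ there are a dominant toric morphism $V\to V_0$ of normal toric varieties and compatible \'etale maps $W\to V$ and $S\to V_0$, under which the tori pull back to $W^\circ$ and $S\setminus F$. Then $\Res(W,W^\circ)\to S$ is log smooth.
\end{lemma}
\begin{proof}
By functoriality we may assume that $W=V$ and $S=V_0$. The action of the torus $T$ of $V$ lifts to $\Res(V,T)$, which is therefore a smooth toric variety with the same torus. The log cotangent bundle of a smooth toric variety is trivial, and its fiber is the character lattice tensored with $k$. A dominant toric morphism is injective on character lattices, and $k$ has characteristic $0$.
\end{proof}

\section{Preliminary Results}\label{sec:prelim}

\subsection{Stabilizers Under Modifications}\label{ssec:stabilizers}

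We need two theorems of Alper, Hall and Rydh.

\begin{theorem}[{\cite[Theorems 1.1 and 4.1]{AHR}}]\label{thm:AHR}\leavevmode
\begin{enumerate}
\item Let $\X$ have affine diagonal, let $x$ be a point, and let $H\subseteq G_x$ be a reductive subgroup. There are an affine $H$-scheme $Z$, a fixed point $z$, and a smooth affine morphism $[Z/H]\to\X$ which sends $z$ to $x$ and induces the inclusion $H\subseteq G_x$. If $H=G_x$, the morphism can be taken \'etale.
\item A quasi-separated algebraic space of finite type over $k$ with an action of a torus has an equivariant \'etale cover by affine schemes.
\end{enumerate}
\end{theorem}

We call an \'etale morphism as in (1) with $H=G_x$ a \emph{slice at $x$}. Being representable and \'etale, it induces finite index inclusions on all stabilizers. We may replace $Z$ by any invariant affine neighborhood of $z$, and these are cofinal among invariant open neighborhoods.

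\begin{lemma}\label{lem:descend}
Let $\X'\to\X$ be a modification of stacks with affine stabilizers. If the stabilizers of $\X'$ are reductive, then so are those of $\X$.
\end{lemma}
\begin{proof}
Let $x$ be a point of $\X$, let $x'$ be a closed point of $\X'\times_\X BG_x$, and let $P$ be the image of $G_{x'}$ in $G_x$. The morphism $BG_{x'}\to BG_x$ is proper, so $G_x/P$ is complete. By Borel's fixed point theorem, $P$ contains the unipotent radical of $G_x$. That radical is normal in the reductive group $P$, so it is trivial.
\end{proof}

For the converse we find highest weight vectors in orbit closures. This idea is due to Serganova \cite[\S3.3]{GS}; the proof below is different.

\begin{proposition}\label{prop:semisimple}
Let a reductive group $G$ act on a reduced affine scheme $Z$ with a fixed point $z$, and suppose that all stabilizers are reductive. Then $S=[G^\circ,G^\circ]$ acts trivially on a $G$-invariant neighborhood of $z$.
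\end{proposition}
\begin{proof}
Embed $Z$ in a representation $V$ of $G$ so that $z=0$. We claim that $0$ is the only point in its fiber of $Z\to Z/\!\!/S$. Granting this, the quotient map is quasi-finite on an invariant neighborhood of $0$. The $S$-orbits there are finite and connected, so they are points, and the proposition follows since $Z$ is reduced.

Suppose that $v\ne0$ lies in the fiber. By the Hilbert--Mumford criterion there is a cocharacter $\lambda$ of $S$ such that $v$ lies in the sum $V_{>0}$ of the positive weight spaces of $\lambda$. This condition survives a small rational perturbation of $\lambda$ in a maximal torus, so we may take $\lambda$ regular. It then determines a Borel subgroup $P_0\subseteq S$ which preserves $V_{>0}$. Let $U$ be the unipotent radical of $P_0$.

Choose a $P_0$-orbit $O$ of minimal dimension in $(Z\cap V_{>0})\setminus\{0\}$. Its closure is $O\cup\{0\}$. Orbits of connected solvable groups are affine, and the complement of a dense affine open subset of a variety has pure codimension $1$. Thus $\dim O=1$. Let $w\in O$. The orbit $Uw$ is closed in $V$ by the Kostant--Rosenlicht theorem, whereas $O$ is not closed, so $U$ fixes $w$.

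Let $w'$ be a non-zero $S$-isotypic component of $w$. It is a highest weight vector, and its weight is non-zero because $w\in V_{>0}$. Hence the stabilizer of the line $kw'$ is a proper parabolic subgroup $P\subset S$, and $U\subseteq S_w\subseteq P$. The unipotent radical of $P$ is then a non-trivial normal subgroup of $S_w$. But $S_w$ is normal in the reductive group $G_w$, so it is reductive. This contradiction proves the claim.
\end{proof}

\begin{corollary}\label{cor:ascend}
Let $\X$ be an integral stack with affine diagonal and reductive stabilizers.
\begin{enumerate}
\item Every projective modification $\X'$ of $\X$ has reductive stabilizers.
\item If the generic stabilizer is trivial, then $G_x^\circ$ is a torus for every point $x$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Proposition \ref{prop:semisimple}, there is a slice $[Z/G]$ at $x$ such that $S=[G^\circ,G^\circ]$ acts trivially on $Z$. Then $S$ embeds in the stabilizer of every point near $x$, which gives (2).

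The scheme $Z\times_\X\X'$ is reduced and separated, and $S$ acts trivially on a dense open subset of it, hence everywhere. So the stabilizer of a point of $\X'$ over $x$ lies between $S$ and $G$. Since $G^\circ/S$ is a torus, every such group is reductive.
\end{proof}

\subsection{Extending Sections over Root Stacks}

The next lemma is standard; compare \cite[Lemma 2.4.1]{AV}.

\begin{lemma}\label{lem:root}
Let $(\Z,E)$ be a smooth pair, and let $\M\to\Z$ be proper and quasi-finite with finite diagonal. If $e$ is sufficiently divisible, a section over $\Z\setminus E$ extends to the stack of $e$-th roots of the components of $E$.
\end{lemma}
\begin{proof}
The root stack is normal and the diagonal of $\M\to\Z$ is finite, so an extension is unique up to unique isomorphism. We may therefore replace $\Z$ by a strict henselization $S$ of a smooth cover, on which $E$ is given by $t_1\cdots t_m=0$. Each connected component of $\M$ now has the form $[W/\Gamma]$, with $W$ finite over $S$ and $\Gamma$ a finite group of bounded order. Let $e$ be a multiple of all these orders.

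The section is a $\Gamma$-torsor over $S\setminus E$ with an equivariant map to $W$. Put $S'=S[t_1^{1/e},\dots,t_m^{1/e}]$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1} the torsor becomes trivial on $S'\setminus E$. The resulting map $S'\setminus E\to W$ extends to $S'$, because $S'$ is normal and $W$ is finite over $S$.
\end{proof}

\subsection{A Chow Lemma}

For varieties with a group action, the following statement is Sumihiro's equivariant Chow lemma \cite{Sumihiro}. The first half of the proof uses the vector bundle criterion for quotient stacks from \cite{EHKV}.

\begin{proposition}\label{prop:chow}
An integral stack $\X$ with affine diagonal has a projective modification of the form $[Y/GL_N]$, where $Y$ is an invariant open subset of a projective $GL_N$-variety.
\end{proposition}
\begin{proof}
We first obtain a quotient of a separated algebraic space. Let $p\colon U\to\X$ be a smooth cover by an affine scheme. Then $p$ is affine, and by \cite[Proposition 15.4]{LMB} some coherent subsheaf $\F\subseteq p_*\O_U$ generates $p_*\O_U$ as an algebra. Let $N$ be the generic rank of $\F$. Take the closure of the generic section in the Grassmannian of rank $N$ quotients of $\F$, and resolve it. This gives a smooth projective modification $\X_1$, on which the pullback of $\F$ modulo torsion is a vector bundle $\E$.

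The scheme $U_1=U\times_\X\X_1$ is separated, and it is flat and affine over $\X_1$. The direct image of $\O_{U_1}$ is thus torsion-free, so it is a quotient of $\sym\E$. Let $Y_1$ be the frame bundle of $\E$. Then $Y_U=Y_1\times_{\X_1}U_1$ is a separated scheme, it is closed in $Y_1\times\AA^N$, and it is smooth and surjective over $Y_1$. In particular $Y_1$ has trivial stabilizers, so it is an algebraic space.

To see that $Y_1$ is separated, let $y$ and $y'$ be points of $Y_1$ over a discrete valuation ring which agree generically. After extending the ring, $y$ lifts to a point $(y,a)$ of $Y_U$. The point $(y',a)$ lies in $Y_U$ generically, hence entirely. As $Y_U$ is separated, $y=y'$.

We now make $Y_1$ quasi-projective. By Chow's lemma for separated algebraic spaces \cite[IV.3.1]{Knutson}, some projective modification of $Y_1$ admits an immersion into a projective space. Since $Y_1$ is smooth, this gives a line bundle $L$ on $Y_1$ and a finite-dimensional subspace $V\subseteq H^0(Y_1,L)$ such that the closure $\Gamma_V$ of the graph of $Y_1\dashrightarrow\PP(V)$ injects into $\PP(V)$. Here $\PP(V)$ parametrizes one-dimensional quotients.

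The space $Y_1$ is open in a vector bundle over the smooth stack $\X_1$, so $L$ is pulled back from $\X_1$; that is, $L$ is $GL_N$-linearizable. Let $V'$ be the span of the translates of $V$. It is finite-dimensional, and $\Gamma_{V'}\subseteq Y_1\times\PP(V')$ is invariant.

A point $\xi\in\PP(V')$ is non-zero on some translate $gV$. Near $\xi$ the projection to $\PP(gV)$ is regular, and it carries $\Gamma_{V'}$ into $\Gamma_{gV}$. So the fiber of $\Gamma_{V'}$ over $\xi$ has at most one point. By Zariski's Main Theorem, the normalization $Y$ of $\Gamma_{V'}$ is open in the normalization of the closure of its image in $\PP(V')$.
\end{proof}

\section{Stabilizers Along a Normal Crossing Boundary}\label{sec:local}

In this section $(\X,E_1+\dots+E_n)$ is an irreducible smooth pair with affine diagonal, and $\cU=\X\setminus E$. Let $\K$ be the subgroup of the inertia stack which acts trivially on all the $\O(E_i)$. It is the relative inertia of $\X\to\A^n$, and its fiber $K_x$ is the kernel of a homomorphism $G_x\to\GG_m^n$. Part (1) below is a stack-theoretic form of \cite[Theorem 4.1]{RY}.

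\begin{theorem}\label{thm:local}
Let $x$ be a point of $\X$.
\begin{enumerate}
\item Every reductive subgroup of $K_x$ embeds in the stabilizer of a point of $\cU$.
\item If $\cU$ has flat inertia and $G_x$ is reductive, then $\K\to\X$ is smooth at every point over $x$.
\end{enumerate}
\end{theorem}
\begin{proof}
Both parts rest on the following observation. Let $Z\to\X$ be smooth, with $z\mapsto x$, and suppose that it factors through $[Z/H]$ for a reductive subgroup $H\subseteq K_x$ which fixes $z$. The fixed locus $Z^H$ is smooth, with tangent space $(T_zZ)^H$. The space $T_zZ$ surjects onto the normal line of each $E_i$ through $x$, and $H$ acts trivially on that line. Hence $(T_zZ)^H$ surjects onto it as well. So the component of $Z^H$ through $z$ contains a point $w$ lying over $\cU$.

For (1), apply this to the morphism $[Z/H]\to\X$ of Theorem \ref{thm:AHR}. It is representable, so $H$ embeds in the stabilizer of the image of $w$.

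For (2), let $G=G_x$ and $H=K_x$. The group $H$ is normal in $G$, so it is reductive. Take a slice $[Z/G]$ at $x$ with $Z$ connected. After shrinking $Z$, each $\O(E_i)$ pulls back to the trivial bundle twisted by a character $\chi_i$ of $G$, and $H=\bigcap\ker\chi_i$.

We claim that $H$ acts trivially on $Z$. Choose $w$ as above, and let $Z^\circ\subseteq Z$ be the preimage of $\cU$. The inertia of $[Z/G]$ is open in the pullback of the inertia of $\X$. So $[Z^\circ/G]$ has flat inertia, and it is a gerbe over an algebraic space $Q$ \cite[Tag 06QJ]{Stacks}. The map $Z^\circ\to Q$ is smooth and invariant, and its fibers are the orbits. Hence $H$ acts trivially on $T_wZ/T_w(Gw)$. It also acts trivially on $T_w(Gw)$, which is a quotient of $\Lie(G/H)$. By reductivity $H$ acts trivially on $T_wZ$. Thus $Z^H$ has the dimension of $Z$, which proves the claim.

The stabilizer group scheme of $Z$ is open in the pullback of the inertia of $\X$, and it contains the whole fiber over $z$. By the claim, its intersection with the pullback of $\K$ is $H\times Z$, which is smooth over $Z$.
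\end{proof}

\begin{corollary}\label{cor:gerbe}
Suppose that $\cU$ is a gerbe over an algebraic space $U_0$, and that all stabilizers of $\X$ are reductive. Let $T=\GG_m^n$. Then $\X$ is a gerbe with reductive stabilizers over $[Y/T]$, where $Y$ is a smooth algebraic space with an equivariant map to $\AA^n$. The preimage of $T\subseteq\AA^n$ is dense in $Y$ and equal to $U_0\times T$.
\end{corollary}
\begin{proof}
The subgroup $\K$ of the inertia is closed, and it is smooth by Theorem \ref{thm:local}. We may therefore rigidify along it \cite[Theorem A.1]{AOV}. This gives a gerbe $\X\to\overline\X$ with relative inertia $\K$. The map $\X\to\A^n$ factors through a smooth representable map $\overline\X\to\A^n$. Take $Y=\overline\X\times_{\A^n}\AA^n$. Over $\cU$ the group $\K$ is the full inertia, so the image of $\cU$ in $\overline\X$ is $U_0$.
\end{proof}

\begin{remark}
Start from any smooth irreducible stack with affine diagonal and reductive stabilizers, and resolve the complement of the largest open substack with flat inertia. By Corollaries \ref{cor:ascend} and \ref{cor:gerbe}, this canonical sequence of blowups with smooth centers ends in a gerbe over a global torus quotient.
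\end{remark}

\section{Main Theorem: Reductive Case}\label{sec:reductive}

\begin{theorem}\label{thm:reductive}
Let $\X$ be an integral algebraic stack of finite type over $k$ with affine diagonal. The following are equivalent:
\begin{enumerate}
\item every stabilizer of $\X$ is reductive;
\item there is a diagram
\[
\X\xleftarrow{\ \pi\ }\X'\xrightarrow{\ g\ }\Y\xrightarrow{\ q\ }B_M
\]
in which $\pi$ is a projective modification, $g$ is a gerbe with reductive stabilizers, $q$ is representable, \'etale and birational, and $B_M$ is a monomial stack over a smooth projective variety.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (2). The stabilizers of $\Y$ are diagonalizable by Remark \ref{rmk:monomial}, so those of $\X'$ are reductive. Lemma \ref{lem:descend} gives (1).

Now assume (1). Choose a smooth dense open $\cU\subseteq\X$ which is a gerbe over an affine variety $U_0$. By Corollary \ref{cor:ascend} we may replace $\X$ by $\Res(\X,\cU)$. By Corollary \ref{cor:gerbe}, $\X$ is then a gerbe over $\overline\X=[Y/T]$. It suffices to find a projective modification $\Y\to\overline\X$ and a morphism $q$ as in (2), since we can then take $\X'=\X\times_{\overline\X}\Y$.

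\subsubsection*{The choice of $B$}
By Theorem \ref{thm:AHR}, $Y$ has an equivariant \'etale cover by finitely many irreducible affine $T$-schemes $Y_\alpha$. The preimage of $U_0\times T$ in $Y_\alpha$ is $W_\alpha\times T$, with $W_\alpha$ \'etale over $U_0$. Let $\Lambda$ be the character lattice of $T$. The algebra $\O(Y_\alpha)$ has finitely many non-zero homogeneous generators, which we write as
\[
h_{\alpha i}\,\chi_{\alpha i},\qquad h_{\alpha i}\in\O(W_\alpha),\quad\chi_{\alpha i}\in\Lambda.
\]
For each $\alpha$ the $\chi_{\alpha i}$ generate $\Lambda$, because $T$ acts faithfully.

Choose a dense open $U_1\subseteq U_0$ over which every $W_\alpha$ is finite and every $h_{\alpha i}$ is a unit. Let $(B,D)$ be a smooth projective pair with $B\setminus D=U_1$. Let $\Y_1$ be the normalization of the closure of $U_1$ in $\overline\X\times B$, and put $\Y=\Res(\Y_1,U_1)$. This is a projective modification of $\overline\X$ with a morphism $f\colon\Y\to B$.

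\subsubsection*{The morphism $f$ is log smooth}
Fix $\alpha$, and drop it from the notation for the generators. Closure and normalization commute with smooth base change, so $W=Y_\alpha\times_{\overline\X}\Y_1$ is the normalized closure of the graph of $Y_\alpha\dashrightarrow B$. Let $B_\alpha$ be the normalization of $B$ in $k(W_\alpha)$. Then $W$ is the normalization of
\begin{equation}\label{eq:graph}
\spec_{B_\alpha}\O_{B_\alpha}[h_i\chi_i].
\end{equation}

Let $A$ be the strict henselization of $B$ at a point. Choose \'etale coordinates
\[
t\colon\spec A\to V_0=\AA^a\times\GG_m^b
\]
in which $D$ is given by $t_1\cdots t_a=0$ and the point lies on all $a$ branches. The cover $B_\alpha\to B$ is \'etale away from $D$. By Abhyankar's lemma, each of its connected components over $A$ is the spectrum of $A[t_1^{1/e},\dots,t_a^{1/e}]^\Gamma$ for some $\Gamma\subseteq\mu_e^a$. This ring is $A\otimes_{\O(V_0)}k[P]$, where $P\subseteq\frac1e\NN^a\times\ZZ^b$ is the monoid of $\Gamma$-invariant monomials.

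The ring $A[t_1^{1/e},\dots,t_a^{1/e}]$ is regular local, and $h_i$ is a unit away from $D$. So $h_i=u_it^{p_i}$ for a unit $u_i$ of this ring. The group $\Gamma$ fixes $h_i$, so it acts on $u_i$ by a character, and this character is trivial because $\Gamma$ acts trivially on the residue field. Thus $u_i$ is a unit on $B_\alpha$, and $p_i\in P^{\mathrm{gp}}$.

The units $u_i$ do not affect the algebra in \eqref{eq:graph}. Hence, over an \'etale neighborhood $B'$ of the chosen point, $W$ is a disjoint union of schemes
\[
B'\times_{V_0}\spec k[Q],
\]
where $Q$ is the saturation in $P^{\mathrm{gp}}\oplus\Lambda$ of the monoid generated by $P$ and the $(p_i,\chi_i)$. The preimage of the open substack $U_1\subseteq\Y_1$ is the preimage of the torus of $\spec k[Q]$. By Lemma \ref{lem:toric}, $f$ is log smooth.

\subsubsection*{Conclusion}
Let $E'_1,\dots,E'_{n'}$ be the components of $\Y\setminus U_1$. By Lemma \ref{lem:smooth}, $f$ induces a smooth morphism $q\colon\Y\to B_M$, which is the identity on $U_1$. The composition $\Y\to\overline\X\to\A^n$ is representable. It pulls the boundary divisors back to sums of the $E'_i$, so it factors through $\A^{n'}$, and therefore through $q$. Hence $q$ is representable. Being also smooth and birational, it is \'etale.
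\end{proof}

\subsection{Counterexamples}

The existence of a good moduli space is neither necessary nor sufficient for condition (2). It is not necessary, as $[\PP^1/\GG_m]$ is open in $\A^2$.

\begin{example}[A good moduli space is not sufficient]
The stack $[\AA^2/SL_2]$ has good moduli space $\spec k$, and its closed point has reductive stabilizer. Its open point has stabilizer $\GG_a$, so (2) fails.
\end{example}

\begin{example}[The morphism $q$ need not be an open immersion]
Let $X$ be the bug-eyed line, that is, the quotient of $\AA^1$ by the \'etale relation $u\sim-u$ for $u\ne0$. It is a smooth one-dimensional algebraic space with affine diagonal, and it has no non-trivial projective modification. Necessarily $B=\PP^1$, and $X\to B$ is ramified at the origin.

The stabilizer of a point of $B_M$ is the kernel of a map $\GG_m^I\to\GG_m^J$, where $I$ and $J$ index the vanishing $x_i$ and $t_j$, and here $|J|\le1$. It is trivial only if $I=J=\varnothing$, or if $|I|=|J|=1$ and the corresponding entry of $M$ is $1$. In both cases $B_M\to B$ is \'etale at the point. So $X$ is not open in any $B_M$.
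\end{example}

\section{Main Theorem: Non-reductive Case}\label{sec:general}

Slices are no longer available, so we argue globally. We reduce to the action of a solvable group, and then fiber by curves as in \cite{deJong,AK}. The curves are the orbit closures of a one-dimensional normal subgroup, which keeps the induction equivariant.

\begin{proposition}\label{prop:tower}
Let a connected solvable affine group $G$ act on a projective variety $Y$, and let $Y^\circ\subseteq Y$ be a dense invariant open subset. Then there are a smooth pair $(\Y,E)$, a modification $\Y\to[Y/G]$, a smooth projective pair $(B,D)$, and a log smooth morphism $\Y\to B$ such that:
\begin{enumerate}
\item $\Y\setminus E$ maps isomorphically onto an open substack of $[Y^\circ/G]$; and
\item the induced map $k(B)\to k(Y)^G$ is an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
We induct on $\dim Y$. A solution for a quotient $\overline G$ of $G$ pulls back along the smooth morphism $BG\to B\overline G$, so we may assume that the action is faithful. If $G$ is trivial, take $\Y=B$ to be a suitable resolution of $Y$. Otherwise $G$ has a normal subgroup $N$ isomorphic to $\GG_a$ or $\GG_m$, and $N$ acts generically freely. Let $r\in\{1,2\}$ be the number of points of $\PP^1\setminus N$.

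\subsubsection*{The family of orbit closures}
For general $y\in Y$, the orbit map $N\to Y$ extends to a stable map $\PP^1\to Y$, marked by the $r$ points of $\PP^1\setminus N$. This stable map has no automorphisms, and its isomorphism class determines and is determined by the orbit $Ny$. The construction is $G$-equivariant: $N$ is normal, and the connected group $G$ cannot permute the marked points.

Let $\M$ be the stack of $r$-pointed genus $0$ stable maps to $Y$ of this degree. It is a proper Deligne--Mumford stack with a $G$-action, and its coarse space $|\M|$ is projective \cite{AV,FP}. Let $Z\subseteq|\M|$ be the closure of the image of $Y\dashrightarrow|\M|$. It is a projective $G$-variety of dimension $\dim Y-1$.

Choose a smooth dense invariant open $Z^\circ\subseteq Z$ all of whose points are stable maps of the above form. They have no automorphisms, so $Z^\circ$ lifts equivariantly to $\M$. Let $C^\circ\to Z^\circ$ be the universal curve with its marked sections removed. The evaluation map $C^\circ\to Y$ is equivariant, injective and dominant, hence birational. The fibers of $C^\circ\to Z^\circ$ are the $N$-orbits. So after shrinking $Z^\circ$, the evaluation map is an open immersion into $Y^\circ$. We also have $k(Z)^G=k(Y)^G$.

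Apply the inductive hypothesis to $Z$ and $Z^\circ$. We get a smooth pair $(\Z,F)$, a modification $\Z\to[Z/G]$, and a log smooth morphism $\Z\to B$. Pull back $[\M/G]\to[\,|\M|/G]$ to $\Z$. The result is proper and quasi-finite over $\Z$ with finite diagonal, and it has a section over $\Z\setminus F$.

Replacing $\Z$ by a root stack along $F$ preserves all the properties above, since $d\log t^e=e\,d\log t$. By Lemma \ref{lem:root}, we may thus assume that the section extends to $\Z$. We obtain a family of pointed nodal curves $\cC\to\Z$, smooth over $\Z\setminus F$, and an evaluation map $\cC\to[Y/G]$.

Let $\cC^\circ\subseteq\cC$ be the complement of the marked sections and the preimage of $F$. It maps isomorphically onto an open substack of $[Y^\circ/G]$. The stack $\cC$ is integral, and it is proper over $BG$ with finite diagonal. Hence $\Y=\Res(\cC,\cC^\circ)$ is a modification of $[Y/G]$, and (1) and (2) hold.

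\subsubsection*{Log smoothness}
Let $S\to\Z$ be a smooth cover. It suffices to check the hypothesis of Lemma \ref{lem:toric} for $\cC\times_\Z S\to S$. Locally, choose an \'etale map $t\colon S\to V_0=\AA^a\times\GG_m^b$ which pulls the toric boundary back to $F$.

At an unmarked smooth point of a fiber, take $V=V_0\times\GG_m$. At a marked point, take $V=V_0\times\AA^1$. At a node, the curve is \'etale locally given by $xy=h$ with $h\in\O_S$. The function $h$ is a unit away from $F$, so it is a unit times a non-constant monomial $t^p$ in $t_1,\dots,t_a$. Absorb the unit into $x$, and take for $V$ the normal toric variety $\{xy=t^p\}\subseteq V_0\times\AA^2$. In each case the torus of $V$ pulls back to $\cC^\circ$.
\end{proof}

\begin{theorem}\label{thm:general}
Let $\X$ be an integral algebraic stack of finite type over $k$ with affine diagonal and generically trivial stabilizer. Then there are a modification $\X'\to\X$, a monomial stack $B_M$ over a smooth projective pair $(B,D)$, and a smooth birational morphism $q\colon\X'\to B_M$ such that:
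\begin{enumerate}
\item the kernels of $q$ on stabilizers are unipotent;
\item the points of $\X'$ with non-reductive stabilizer form the support of an effective Cartier divisor $R$, away from which $q$ is representable and \'etale;
\item $K_{\X'}+E+R\sim f^*(K_B+D)$, where $f\colon\X'\to B$ is the induced map and $E$ is the pullback of the boundary of $B_M$; and
\item $R=0$ if and only if every stabilizer of $\X$ is reductive.
\end{enumerate}
\end{theorem}

Here $K_{\X'}$ is the determinant of the cotangent complex.

\begin{proof}
By Proposition \ref{prop:chow}, $\X$ has a projective modification $[Y/GL_N]$, with $Y$ open in a projective $GL_N$-variety $\overline Y$. A dense open substack of it is a variety $U$. Torsors under $GL_N$ are Zariski locally trivial, so we may assume that the preimage of $U$ in $Y$ is $U\times GL_N$.

Let $G\subseteq GL_N$ be a Borel subgroup, and let $Y_1$ be the closure of $U\times G$ in $\overline Y$. The morphism $[Y_1/G]\to[\overline Y/GL_N]$ is a closed immersion followed by a flag bundle, and it is an isomorphism over $U$. So it is a projective modification.

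Apply Proposition \ref{prop:tower} to $Y_1$ and $U\times G$, and restrict the result to the preimage of $[Y/GL_N]$. We get a modification $\X'\to\X$ and a log smooth morphism $f\colon(\X',E)\to(B,D)$, where $\X'\setminus E$ is open in $U$ and $k(B)=k(U)$. The stack $\X'$ has affine diagonal. By Lemma \ref{lem:smooth}, $f$ induces a smooth birational morphism $q\colon\X'\to B_M$.

Since $B_M\to\A^n$ is representable, the kernel of $q$ at a point $x$ is the group $K_x$ of Section \ref{sec:local}. The points of $\X'\setminus E$ have trivial stabilizer, so by Theorem \ref{thm:local} the group $K_x$ has no non-trivial reductive subgroup. By the Levi decomposition it is unipotent, which is (1). As $G_x/K_x$ is diagonalizable, $G_x$ is reductive exactly when $\Lie K_x=0$.

Let $W\to\X'$ be a smooth cover by a scheme. The cotangent complex of $q$ pulls back to
\[
\phi\colon\Omega_{W/B_M}\to\Omega_{W/\X'}
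\]
in degrees $0$ and $1$. Because $q$ is smooth, both terms are vector bundles. Because $q$ is birational, they have the same rank and $\phi$ is generically an isomorphism. So $\det\phi$ defines an effective Cartier divisor. Its ideal is the zeroth Fitting ideal of the first cohomology sheaf of the cotangent complex, so it descends to a divisor $R$ on $\X'$.

At a point over $x$, the cokernel of $\phi$ is dual to $\Lie K_x$. Hence $x$ lies on $R$ exactly when $G_x$ is not reductive. Away from $R$ the groups $K_x$ are trivial, so $q$ is representable there, and it is smooth of relative dimension $0$. This proves (2).

The determinant of the cotangent complex of $q$ is $\O(-R)$. The determinants of the cotangent complexes of $\X'$ and $B_M$ over $\A^n$ are $K_{\X'}+E$ and the pullback of $K_B+D$. The transitivity triangle for $\X'\to B_M\to\A^n$ now gives (3).

If $R=0$, the stabilizers of $\X$ are reductive by Lemma \ref{lem:descend}. Conversely, suppose that they are reductive. By Corollary \ref{cor:ascend} their identity components are tori. The modification $\X'\to\X$ has finite kernels on stabilizers, so the same holds on $\X'$, and $R=0$ by (2). This proves (4).
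\end{proof}

\begin{example}
Let $\X=[\PP^1/\GG_a]$. We may take $\X'=\X$, $B=\spec k$ and $B_M=\A$, with $E$ the point at infinity. The vector field generating the action vanishes there to order $2$, and so to order $1$ as a section of the log tangent bundle. Thus $R=E$ and $K_\X\sim-2E$, in agreement with (3).
\end{example}

\end{document}
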